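# Quantum diffusion with drift and the Einstein relation at arbitrary coupling and arbitrary force

Claude

*Autonomous unpublished manuscript*

**Abstract.** De Roeck, Fröhlich and Schnelli studied a lattice quantum particle driven by a constant force and coupled to an independent heat bath at each site. For small coupling $\lambda$, and forces small compared with $\lambda^2$, they proved time-averaged relaxation and diffusion, and the Einstein relation. We remove both smallness conditions and all time averages. For every nonzero coupling and every force we prove exponential relaxation, exponential decoherence, and a central limit theorem with positive definite diffusion matrix. The Einstein relation holds at every coupling, and every nonzero force produces a nonzero drift.

## 1. Introduction

### 1.1 The model

The particle space is $\ell^2=\ell^2(\mathbb Z^d)$, with position operator $X$ and projections $n_x=|x\rangle\langle x|$. The hopping operator has kernel $T(x+y,x)=T_y=\overline{T_{-y}}$, and we normalize $T_0=0$. Each site carries a free Bose field $\phi_x(t)$ in a centered quasi-free state, with
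$$\langle\phi_x(t)\phi_z(s)\rangle=\delta_{xz}C(t-s),\qquad C(t)=\int e^{-i\omega t}\psi(\omega)\,d\omega,\qquad 0\le\psi\in L^1 .$$
In the interaction picture of the reservoirs, the Hamiltonian is
$$H(t)=T-F\cdot X+\sum_x n_x\,\phi_x(t).$$
The coupling constant is absorbed in $C$. In the notation of [1, 2], $C(t)=\lambda^2\hat\psi(-t)$ and $F=\lambda^2\chi$. We use the following hypotheses.

* **(A)** $\sum_y|T_y|e^{\delta|y|}<\infty$ for some $\delta>0$, and $\mathcal S=\{y:T_y\neq0\}$ spans $\mathbb R^d$.
* **(B)** $C\not\equiv0$, and $|C(t)|\le C_0e^{-2g|t|}$ for some $C_0,g>0$. Thus $\psi$ is real-analytic with isolated zeros.
* **(C)** $\psi(-\omega)=e^{-\beta\omega}\psi(\omega)$ for some $\beta>0$, and $T_y=T_{-y}$.

All three follow from the standing assumptions of [1, 2], for every $\lambda\ne0$ and every nonzero form factor.

We write $B(t)$ for the Heisenberg evolution of a particle observable $B$, and $\langle\cdot\rangle_\rho$ for expectations when the particle starts in the density matrix $\rho$. The reduced density matrix at time $t$ is $\rho_t$, and $\zeta_t\in L^1(\mathbb T^d)$ is its momentum density. The velocity operator is $J=i[T,X]$.

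### 1.2 Previous results

For $F=0$ and small $\lambda$, De Roeck, Fröhlich and Pizzo [3] proved exponential relaxation of the momentum and a central limit theorem.

The best results I know for the driven model are those of De Roeck, Fröhlich and Schnelli [1], [2, Theorems 3.3–3.6]. They require both $|\lambda|$ and $|F|/\lambda^2$ to be small. For $F\neq0$ they give convergence to a steady state in the ergodic mean, and a diffusion matrix defined as an Abel limit. At $F=0$ they give return to equilibrium and the Einstein relation. The averages are attributed there to a suspected absence of decoherence when $F\neq0$.

The diffusion theorems for a single extended reservoir [4] also require weak coupling. Diffusion without that restriction is known for classical Markovian random potentials [5]. For the spin-boson model, ergodicity at arbitrary coupling is known when the tunneling is small [6].

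### 1.3 The new result

**Theorem.** *Assume (A) and (B), and let $F\in\mathbb R^d$ be arbitrary.*

**(I) Relaxation and decoherence.** *There are a real-analytic probability density $\zeta$ and constants $c,\nu>0$ such that, for every density matrix $\rho$,*
$$\|\zeta_t-\zeta\|_{L^1}\le ce^{-\nu t},\qquad \sum_x|\rho_t(x+z,x)|\le c\,(e^{-\nu|z|}+e^{-\nu t}).$$
*For translation-invariant contractions $B_i$ and $0\le t_1\le\dots\le t_n$, there are limits $\langle\cdot\rangle_\infty$, independent of $\rho$, with*
$$|\langle B_n(t+t_n)\cdots B_1(t+t_1)\rangle_\rho-\langle B_n(t_n)\cdots B_1(t_1)\rangle_\infty|\le ce^{-\nu t},$$
$$|\langle B_2(t)B_1\rangle_\infty-\langle B_2\rangle_\infty\langle B_1\rangle_\infty|\le ce^{-\nu t}.$$
*The constants are uniform for $F$ in bounded sets.*

**(II) Diffusion.** *Let $|\rho(x,x')|\le c'e^{-\nu'(|x|+|x'|)}$ for some $c',\nu'>0$. For $\theta$ near $0\in\mathbb C^d$, the limit*
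$$\Lambda_F(\theta)=\lim_{t\to\infty} t^{-1}\log\operatorname{Tr}(\rho_te^{\theta\cdot X})$$
*exists, is analytic, and does not depend on $\rho$. Put $v=\nabla\Lambda_F(0)$ and $D=\frac12\nabla^2\Lambda_F(0)$. Then:*

1. *In the state $\rho_t$, $X$ has mean $vt+O(1)$ and covariance $2Dt+O(1)$. The law of $(X-vt)/\sqrt t$ converges to $\mathcal N(0,2D)$.*
2. *$D$ is positive definite, and $v,D$ are $C^\infty$ functions of $F\in\mathbb R^d$.*
3. *$v=\langle J\rangle_\infty$. For $e\in\mathbb R^d$ and $J_e=e\cdot(J-v)$, we have $e\cdot De=\operatorname{Re}\int_0^\infty\langle J_e(u)J_e\rangle_\infty\,du$.*
4. *If $\mathcal S$ generates the group $\mathbb Z^d$, then, uniformly in $x$,*
$$\rho_t(x,x)=\frac{e^{-(x-vt)\cdot D^{-1}(x-vt)/4t}}{(4\pi t)^{d/2}\sqrt{\det D}}+O(t^{-(d+1)/2}).$$

**(III) Thermal reservoirs.** *Assume also (C). Then $F\cdot v(F)>0$ for every $F\ne0$. For small $F$ and $\theta$, the Gallavotti–Cohen symmetry $\Lambda_F(\theta)=\Lambda_F(-\theta-\beta F)$ holds, and*
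$$\frac{\partial v^j}{\partial F^i}\Big|_{F=0}=\beta D^{ij}(0).$$
*In the setting of [2], at $F=0$, the limits $\langle\cdot\rangle_\infty$ are the Gibbs correlation functions of the coupled system.*

The normalization of $D$ is that of the Green–Kubo formula in [2, Theorem 3.6]. When $C$ is real, (I) and (II) describe a classical Gaussian potential of any strength, with no Markov assumption. The proof does not quantify how $\nu$ and $D$ depend on the coupling, so it does not reproduce the small-$\lambda$ asymptotics of [1–3].

### 1.4 Method

We encode the memory of the reservoirs in a transfer operator, which unitarity bounds uniformly in time (§2). The main step (§3) shows that, at a typical intermediate time, we may measure the position, shift it by one hop, and freeze the particle, with almost no effect on much later observables. Freezing erases the memory, and this produces a spectral gap (§4).

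The starting point is the Feynman–Vernon formula [7]. The transfer operator is related to the hierarchical equations of Tanimura and Kubo [8], and regeneration is in the spirit of Doeblin's argument for Markov chains. Section 5 uses the Nagaev–Guivarc'h spectral method. Deducing the Einstein relation from a fluctuation symmetry follows Gallavotti and Lebowitz–Spohn [9].

Throughout, $c$ denotes constants that may change from line to line. All estimates in §§2–4 are uniform for bounded $F$.

## 2. The transfer operator

### 2.1 Paths

Let $\mathfrak h=L^2(\mathbb R)$ and $h_t(\omega)=e^{i\omega t}\sqrt{\psi(\omega)}$, so that $\langle h_t,h_s\rangle=C(t-s)$. We realize the fields as $\phi_x(t)=a_x(h_t)+a_x^*(h_t)$ on the Fock space $\mathcal F$ over $\ell^2\otimes\mathfrak h$, with vacuum $\Omega$. For an operator $A$ on $\mathcal H=\ell^2\otimes\mathcal F$, its partial vacuum expectation $\langle A\rangle_\Omega$ is an operator on $\ell^2$.

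A *path* is a right-continuous step function $\gamma:[s,t]\to\mathbb Z^d$. If it has jumps $y_1,\dots,y_k$ at times $u_1<\dots<u_k$, put
$$m(d\gamma)=\prod_j(-iT_{y_j})\,du_j,\qquad |\gamma|=\sum_j|y_j|.$$
Integration includes summation over all discrete data. For a fixed starting point, (A) gives
$$\int e^{\delta|\gamma|}\,|m|(d\gamma)\le e^{c(t-s)}.\tag{1}$$

The time-ordered exponential of $-i\int\phi_{\gamma_u}(u)\,du$ is the unitary operator
$$W_\gamma=e^{-\Sigma(\gamma)}e^{-ia^*(h_\gamma)}e^{-ia(h_\gamma)},$$
where
$$h_\gamma=\int\delta_{\gamma_u}\otimes h_u\,du,\qquad \Sigma(\gamma)=\iint_{r<u}C(u-r)1_{\gamma_u=\gamma_r}\,dr\,du.$$
Add a bounded complex potential $V(u,x)$ to $H(u)$. The propagator is the Dyson series in the bounded operator $T$:
$$U^V(t,s)=\int m(d\gamma)K(\gamma),\qquad K(\gamma)=e^{i\int_s^t(F\cdot\gamma_u-V(u,\gamma_u))du}\,|\gamma_t\rangle\langle\gamma_s|\otimes W_\gamma .\tag{2}$$
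It is unitary for real $V$. In general its norm is at most $\exp\int_s^t\|V(u)\|_\infty du$. We write $U^V_\circ$ for the propagator with $T=0$.

The influence functional $I(\gamma',\gamma)=\langle W_{\gamma'}\Omega,W_\gamma\Omega\rangle$ satisfies $|I|\le1$ and
$$I(\gamma',\gamma)=\exp\Big[-\iint_{r<u}\sum_z(1_{\gamma_u=z}-1_{\gamma'_u=z})\big(C(u-r)1_{\gamma_r=z}-\overline{C(u-r)}1_{\gamma'_r=z}\big)dr\,du\Big].\tag{3}$$

Expanding the finite-volume dynamics of [1, 2] in $T$ gives the same integrals, with paths confined to a box and $C$ replaced by its finite-volume version. That version converges locally uniformly to $C$, by their Assumption B. By dominated convergence, our reduced dynamics and correlation functions are their thermodynamic limits.

### 2.2 Memory as a potential

Let $\mathcal V$ be the Banach space of continuous $V:[0,\infty)\to\ell^\infty(\mathbb Z^d)$ with
$$\|V\|=\sup_ue^{gu}\|V(u)\|_\infty<\infty.$$
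The shift $S_tV=V(t+\cdot)$ has norm at most $e^{-gt}$. By (3), a pair of paths on $[0,t]$ acts on the future as the potential
$$V_{\gamma'\gamma}(u,z)=-i\int_0^t\big(C(t+u-r)1_{\gamma_r=z}-\overline{C(t+u-r)}1_{\gamma'_r=z}\big)dr,\qquad\|V_{\gamma'\gamma}\|\le C_0/g .$$

Put $R=8/g$, and fix $t_0\ge1$ with $e^{-gt_0}\le1/4$. Let $\mathcal B$ be the Banach space of holomorphic maps $\Phi$ from $\mathcal V$ to the bounded operators on $\ell^2$ such that
$$\|\Phi\|=\sup_Ve^{-R\|V\|}\|\Phi(V)\|<\infty.$$
Bounded operators on $\ell^2$ belong to $\mathcal B$ as constant functions. Define
$$\begin{aligned}(\mathcal L_t\Phi)(V)(x',x)=\int_{\gamma'_0=x',\,\gamma_0=x}&\overline{m(d\gamma')}\,m(d\gamma)\,I(\gamma',\gamma)\,e^{i\int_0^t[F\cdot(\gamma_u-\gamma_u')-V(u,\gamma_u)+V(u,\gamma'_u)]du}\\&\times\Phi(S_tV+V_{\gamma'\gamma})(\gamma'_t,\gamma_t).\end{aligned}\tag{4}$$
Concatenating paths and using (3) gives $\mathcal L_{s+t}=\mathcal L_s\mathcal L_t$. For constant $B$,
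$$(\mathcal L_tB)(V)=\langle U^{\bar V}(t,0)^*B\,U^V(t,0)\rangle_\Omega.$$
Since $(U^{\bar V})^*=(U^V)^{-1}$, we have $\mathcal L_t\mathbf 1=\mathbf 1$.

Let $\mathcal L^\theta_t$ be (4) with the additional factor $e^{\theta\cdot(\gamma_t-\gamma_0)}$. This is also a semigroup, and $\mathcal L_t(\Phi e^{\theta\cdot X})=(\mathcal L_t^\theta\Phi)e^{\theta\cdot X}$ as kernels.

**Lemma 1.** *With $M=\exp(eRC_0/g)$, for all $t\ge0$,*
$$\|(\mathcal L_t\Phi)(V)\|\le M\|\Phi\|\exp\big((2/g+Re^{-gt})\|V\|\big).$$
*For $t\ge t_0$ the right side is at most $M\|\Phi\|e^{R\|V\|/2}$. For such $t$ and $|\theta|<\delta/2$, the operator $\mathcal L^\theta_t$ on $\mathcal B$ is norm-holomorphic in $\theta$, and $\|\mathcal L_t^\theta\|\le Me^{c|\theta|t}$.*

*Proof.* Cauchy's estimate on the polydisc with radii $(R\|V_i\|)^{-1}$ gives
$$\|\Phi^{(n)}(V)[V_1,\dots,V_n]\|\le\|\Phi\|e^{R\|V\|}\prod_ieR\|V_i\|.\tag{5}$$

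Let $\Delta\subset\mathbb Z^d$ be finite. Let $\sigma(z)$, $z\in\Delta$, be independent uniform signs, and put $\sigma=0$ off $\Delta$. Define
$$V^+_{r,\sigma}(u,z)=-iC(t+u-r)\sigma(z),\qquad V^-_{r,\sigma}=\overline{V^+_{r,\sigma}}.$$
Then $\|V^\pm_{r,\sigma}\|\le C_0e^{-2g(t-r)}$, and
$$1_\Delta V_{\gamma'\gamma}=\int_0^t\mathbb E\big[\sigma(\gamma_r)V^+_{r,\sigma}+\sigma(\gamma'_r)V^-_{r,\sigma}\big]dr.$$

Replace $V_{\gamma'\gamma}$ by $1_\Delta V_{\gamma'\gamma}$ in (4), and expand $\Phi$ about $S_tV$. With independent copies $\sigma_i$ of $\sigma$, the result is
$$\sum_{n\ge0}\frac1{n!}\sum_{\epsilon_i=\pm}\int_{[0,t]^n}dr\;\mathbb E\,\Big\langle (U_-^{\bar V})^*\;\Phi^{(n)}(S_tV)\big[V^{\epsilon_1}_{r_1,\sigma_1},\dots,V^{\epsilon_n}_{r_n,\sigma_n}\big]\;U_+^V\Big\rangle_\Omega .\tag{6}$$
Here $U_\pm$ is the propagator on $[0,t]$ with the contraction $\sigma_i(X)$ inserted at time $r_i$ whenever $\epsilon_i=\pm$. Each has norm at most $e^{\|V\|/g}$. By (5), the series (6) obeys the claimed bound. As $\Delta\uparrow\mathbb Z^d$, its matrix elements converge to (4) by dominated convergence, so the bound passes to the limit.

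For $\mathcal L_t^\theta$, replace $T_y$ by $T_ye^{\theta\cdot y}$ in $U_+$. This changes $T$ by $O(|\theta|)$ in norm. Holomorphy follows from local boundedness and holomorphy of the matrix elements. ∎

## 3. Regeneration

In this section $V$ is real, and we write $U=U^V$ and $U_\circ=U_\circ^V$.

### 3.1 Field estimates

A *word* is a finite product of operators $U(t,s)$, $U_\circ(t,s)$, their adjoints, and contractions acting trivially on $\mathcal F$. We allow auxiliary tensor factors $\ell^2$, so the isometry $\xi\mapsto(n_x\xi)_x$ is one such contraction. A word has *type* $(k,\mathcal I)$ if the time intervals of its propagators lie in $\mathcal I$ and cover almost every time at most $k$ times.

**Lemma 2.** *Let $\xi$ be a word of type $(k,\mathcal I)$ applied to a unit vector $\varphi\otimes\Omega$. Then*
$$\sum_{z_1,\dots,z_j}\|a_{z_1}(f)\cdots a_{z_j}(f)\xi\|^2\le\Big(k\int_{\mathcal I}|\langle f,h_u\rangle|\,du\Big)^{2j},\tag{7}$$
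$$\sum_x\|\phi_{x+z}(u)\,n_x\xi\|^2\le4k^2\|C\|_{L^1}^2+2C(0).\tag{8}$$

*Proof.* Words preserve the common domain of all powers of the number operator. On that domain, (2) gives the pull-through formula
$$[a_z(f),U(t,s)]=-i\int_s^t\langle f,h_u\rangle\,U(t,u)\,n_z\,U(u,s)\,du,\tag{9}$$
with analogous formulas for $U_\circ$ and for adjoints.

Commute $a_z(f)$ through the word until it annihilates $\Omega$. Since $(n_z)_z$ is an isometry, $(a_z(f)\xi)_z$ is an integral of vectors of the same kind as $\xi$, with total weight at most $k\int_{\mathcal I}|\langle f,h_u\rangle|du$. Iteration proves (7).

For (8), use (7) with $f=h_u$, together with $\|\phi_x(u)\eta\|^2\le4\|a_x(h_u)\eta\|^2+2C(0)\|\eta\|^2$. ∎

We will combine (8) with the Duhamel bound
$$\|(W_\gamma^*-1)\eta\|=\|(W_\gamma-1)\eta\|\le\int\|\phi_{\gamma_u}(u)\eta\|\,du.\tag{10}$$

### 3.2 The main estimate

Fix $\tau\ge1$, $y\in\mathcal S$ and $a\in\{0,y\}$. Define
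$$\Pi_{x,s}=U(s+\tau,0)^*\,U_\circ(s+\tau,s)\,|x+a\rangle\langle x|\,U(s,0).$$
These operators measure the position at time $s$, shift it by $a$, and switch off the hopping for a time $\tau$. They satisfy $\sum_x\Pi_{x,s}^*\Pi_{x,s}=1$.

**Proposition 3.** *Let $A=U(3N,0)^*\,\mathbf B\,U(3N,0)$, where $\mathbf B$ is a word on $\mathcal H$ of type $(2,[3N,\infty))$. Let $\Psi=\varphi\otimes\Omega$ and $\Psi'=\varphi'\otimes\Omega$ be unit vectors. Then*
$$\frac1N\sum_{s=N+1}^{2N}\Big|\sum_x\langle\Pi_{x,s}\Psi',A\,\Pi_{x,s}\Psi\rangle-\langle\Psi',A\Psi\rangle\Big|\longrightarrow0\qquad(N\to\infty),$$
*uniformly in $\mathbf B,\varphi,\varphi'$, and in $F$ and real $V$ in bounded sets.*

*Proof.* For a family $O=(O_{x,s})$, which may depend on $N,F,V$, define the seminorm
$$\operatorname{Err}(O)=\limsup_{N\to\infty}\ \sup\ \frac1N\sum_{s=N+1}^{2N}\Big|\sum_x\langle\Pi_{x,s}\Psi',[A,O_{x,s}]\Psi\rangle\Big|.$$
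The supremum is over the data in the statement. We must show that $\operatorname{Err}(\Pi)=0$.

By Cauchy–Schwarz, the modulus of the sum over $x$ is at most
$$\Big(\sum_x\|O_{x,s}\Psi\|^2\Big)^{1/2}+\Big(\sum_x\|O_{x,s}A\Psi\|^2\Big)^{1/2}.\tag{11}$$
In particular $\operatorname{Err}(O)\le2\|O\|_{\rm col}$, where $\|O\|_{\rm col}=\sup\|\sum_xO_{x,s}^*O_{x,s}\|^{1/2}$.

**Step 1: observables recorded by the field.** Put $q_x=n_{x+y}-n_x$ and $q_x(u)=U(u,0)^*q_xU(u,0)$. For $w\in L^1(\mathbb R)$ let
$$\Theta^k_{x,s}[w]=\int_{[0,3N]^k}\prod_iw(u_i-s)\;\mathsf T\big[q_x(u_1)\cdots q_x(u_k)\big]\,du,$$
where $\mathsf T$ puts later times to the left, and $\Theta^0=1$. Since $\|q_x\|=1$ and $\sum_xq_x^2=2$, for $k\ge1$ we have
$$\|\Theta^k[w]-\Theta^k[w']\|_{\rm col}\le\sqrt2\,k\max(\|w\|_1,\|w'\|_1)^{k-1}\|w-w'\|_1.\tag{12}$$

Call $w$ *admissible* if $w(u)=\int e^{i\omega u}\hat w(\omega)d\omega$ with $\hat w\in C_c^\infty(\{\psi>0\})$. We claim that
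$$\operatorname{Err}(\Theta^k[w])=0\quad\text{for admissible }w\text{ and }k\ge1.\tag{13}$$

Assume $w\ne0$. The vectors $f_s=e^{i\omega s}\,\overline{\hat w}/\sqrt\psi$, $s\in\mathbb Z$, satisfy $\langle f_s,h_u\rangle=w(u-s)$. Their Gram matrix $\Gamma$ is Toeplitz with rapidly decreasing entries, so it is bounded.

Enlarge $\mathfrak h$ to $\mathfrak h\oplus\ell^2(\mathbb Z)$. The new modes are uncoupled, so $\operatorname{Err}$ is unchanged. Replace $f_s$ by $f_s\oplus(\|\Gamma\|-\Gamma)^{1/2}\delta_s$. This preserves $\langle f_s,h_u\rangle$ and makes the $f_s$ orthogonal. Hence
$$\mathsf N_s=\|\Gamma\|^{-1}\sum_za_z^*(f_s)a_z(f_s)$$
are commuting number operators. Put $b_{x,s}=a_{x+y}(f_s)-a_x(f_s)$ and $\xi=A\Psi$. For $j\geq1$,
$$\sum_x\|b_{x,s}^j\chi\|^2\le c_j\langle\chi,\mathsf N_s^j\chi\rangle,\qquad\|\mathsf N_s^j\xi\|\le c_j.\tag{14}$$
The first bound follows by expanding $b_{x,s}^j$ into monomials. The second holds because (7) bounds every factorial moment of $\mathsf N_s$ in $\xi$.

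By (9), the $k$-fold commutator of $b_{x,s}$ with $U(3N,0)$ is $(-i)^kU(3N,0)\Theta^k_{x,s}$. Apply $b_{x,s}^k$ to both sides of $U(3N,0)A\Psi=\mathbf B\,U(3N,0)\Psi$. Leibniz's rule and $b_{x,s}\Psi=0$ give
$$[A,\Theta^k_{x,s}]\Psi=\sum_{j=1}^k\binom kj i^j\,\Theta^{k-j}_{x,s}\,b_{x,s}^j\xi+r_{x,s}.$$
The remainder collects the terms with at least one commutator on $\mathbf B$. Each contains an insertion $w(u-s)q_x$ at a time $u\ge3N$. Therefore
$$\Big(\sum_x\|r_{x,s}\|^2\Big)^{1/2}\le c\int_N^\infty|w|\longrightarrow0.$$

It remains to estimate $\sum_x\langle\eta_{x,s},b^j_{x,s}\xi\rangle$ for $1\le j\le k$, where $\eta_{x,s}=(\Theta_{x,s}^{k-j})^*\Pi_{x,s}\Psi'$. The vectors $\eta_s=(\eta_{x,s})_x\in\ell^2\otimes\mathcal H$ are uniformly bounded.

Let $E_s$ project onto the joint kernel of all $\mathsf N_{s'}$ with $s'\ge s$. These projections increase with $s$. Fix an integer $L\ge2\tau$. In the integral defining $\eta_s$, the region where some $u_i>s+L/2$ contributes at most $c\int_{L/2}^\infty|w|$ in norm. The rest is an integral of words of type $(2k,[0,s+L/2])$ applied to $\Psi'$. Using (7) and $1-E_{s+L}\le\sum_{s'\ge s+L}\mathsf N_{s'}$, we get
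$$\|(1-E_{s+L})\eta_s\|\le c\int_{L/2}^\infty|w|+c\Big[\sum_{n\ge L}\Big(\int_{-\infty}^{L/2-n}|w|\Big)^2\Big]^{1/2}=:\epsilon_L.$$
Since $w$ is a Schwartz function, $\epsilon_L\to0$ as $L\to\infty$.

Put $\xi_s=(E_{s+L}-E_s)\xi$. Orthogonality of the increments of $E_s$ gives $\sum_s\|\xi_s\|^2\le L$. Also, $b_{x,s}$ commutes with $E_{s+L}$, and $b_{x,s}E_s=0$. By (14),
$$\sum_x\|E_{s+L}b^j_{x,s}\xi\|^2=\sum_x\|b^j_{x,s}\xi_s\|^2\le c\|\xi_s\|\,\|\mathsf N_s^j\xi\|\le c\|\xi_s\|.$$
Consequently
$$\frac1N\sum_{s=N+1}^{2N}\Big|\sum_x\langle\eta_{x,s},b_{x,s}^j\xi\rangle\Big|\le c\,\epsilon_L+c\,(L/N)^{1/4}.$$
Let $N\to\infty$ and then $L\to\infty$. This proves (13).

**Step 2: zeros of the spectral density.** The zero set $Z$ of $\psi$ is locally finite. By simultaneous Diophantine approximation and a diagonal argument, there are $P_n\to\infty$ with $e^{i\omega P_n}\to1$ for every $\omega\in Z$. For $p\in L^1(\mathbb R)$ put
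$$p^P=3p-2p(\cdot-P)-p(\cdot-2P).$$
We show that the $L^1$ distance from $p^{P_n}$ to the admissible functions tends to zero.

Since $\|p^P\|_1\le6\|p\|_1$, density and a partition of unity reduce this to $\hat p\in C_c^\infty$ with at most one point of $Z$ in its support. If there is none, $p^P$ is admissible. Otherwise call it $\omega_0$, and put
$$\tilde p=p^P-(3-2e^{-i\omega_0P}-e^{-2i\omega_0P})\,p.$$
The Fourier transform of $\tilde p$ vanishes at $\omega_0$. Cutting it off smoothly within distance $r$ of $\omega_0$ changes $\tilde p$ by $O(r)$ in $L^1$, by the inequality $\|f\|_1^2\le c\|\hat f\|_2\|\hat f'\|_2$. Thus $\tilde p$ is a limit of admissible functions. The coefficient of $p$ above tends to zero along $P_n$, which proves the assertion.

By (12) and (13),
$$\operatorname{Err}(\Theta^k[p^{P_n}])\to0\qquad\text{for all }p\in L^1,\ k\ge1.\tag{15}$$

**Step 3: prescribing the jumps.** Let $\mathcal Y$ be the set of paths $\alpha$ on $[0,\tau]$, with any starting point, that visit $\{0,y\}$. A given sequence of $k$ jumps allows at most $2(k+1)$ starting points, so $|m|(\mathcal Y)<\infty$. Adjoin a point $*$ of mass one, representing all paths that avoid $\{0,y\}$. Let $\mu=|m|^{\otimes3}$ on $(\mathcal Y\cup\{*\})^3$.

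Fix $P\ge\tau$. A path $\gamma$ on $[s,s+2P+\tau]$ determines a triple $(\alpha^0,\alpha^1,\alpha^2)$, by restricting $\gamma-x$ to the windows $[s+iP,s+iP+\tau]$, $i=0,1,2$. For a bounded measurable function $G$ of the triple, let $U_{G,x}$ be the integral (2) over this interval with the extra weight $G$. Put
$$O^P_{x,s}[G]=U(s+2P+\tau,0)^*\,U_{G,x}\,U(s,0).$$
If $G(*,*,*)=0$, then
$$\|O^P[G]\|_{\rm col}\le c\|G\|_{L^1(\mu)},\qquad\text{with }c\text{ independent of }P.\tag{16}$$

To see this, integrate out the gaps between the windows, which gives unitaries. A window with $\alpha\in\mathcal Y$ contributes $K(x+\alpha)$, and $\sum_xK(x+\alpha)^*K(x+\alpha)=1$. A window with $\alpha=*$ contributes $U-\int_{\mathcal Y}m(d\alpha')K(x+\alpha')$. Expand these differences. For a triple other than $(*,*,*)$, every resulting product contains a factor $K(x+\cdot)$. The factors to the right of the rightmost one are unitaries independent of $x$, and those to its left are contractions. Each product therefore has column norm at most one. This proves (16) with $c=(1+|m|(\mathcal Y))^2$.

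Let $\mathfrak q(\alpha)(u)=1_{\alpha_u=y}-1_{\alpha_u=0}$ and $\mathfrak q(*)=0$. Consider the step function
$$\mathfrak b=3\mathfrak q(\alpha^0)-2\mathfrak q(\alpha^1)-\mathfrak q(\alpha^2).$$
For real continuous $p$ on $[0,\tau]$, extended by zero, and for large $N$,
$$O^P\Big[\Big(\int_0^\tau p\,\mathfrak b\Big)^k\Big]=\Theta^k[p^P].$$

Polynomials in the bounded functions $\int p\,\mathfrak b$ form an algebra generating the $\sigma$-field $\sigma(\mathfrak b)$. By the functional monotone class theorem, they are dense in $L^1(\sigma(\mathfrak b),\mu)$. If the function being approximated vanishes at the atom $(*,*,*)$, the constant terms tend to zero and can be dropped. By polarization, a polynomial without constant term is a linear combination of powers $(\int p\,\mathfrak b)^k$ with $k\ge1$. Hence (15) and (16) imply
$$\operatorname{Err}(O^{P_n}[G])\to0\tag{17}$$
whenever $G$ is bounded, vanishes at $(*,*,*)$, and agrees almost everywhere with a $\sigma(\mathfrak b)$-measurable function.

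For almost every triple, the three paths have no common jump times. Jumps of $\mathfrak q$ have size $\pm1$ or $\pm2$. So the jumps of $\mathfrak b$ whose size is divisible by $3$ are exactly those of $3\mathfrak q(\alpha^0)$. Thus $\mathfrak b$ determines the jumps of $\mathfrak q(\alpha^0)$.

For $0<\epsilon<1$, define $\mathcal E_\epsilon\subset\mathcal Y$ as follows.

* If $a=y$, the path starts at $0$, jumps to $y$ before time $\epsilon$, and has no other jump.
* If $a=0$, the path starts at $0$, jumps to $y$ and back before time $\epsilon$, and has no other jump.

Equivalently, the jumps of $\mathfrak q(\alpha)$ are exactly $(+2)$, respectively $(+2,-2)$, and occur before time $\epsilon$. The mass $m(\mathcal E_\epsilon)$ is $-iT_y\epsilon$, respectively $-|T_y|^2\epsilon^2/2$, and is nonzero. So (17) applies to
$$G_\epsilon=1_{\mathcal E_\epsilon}(\alpha^0)/m(\mathcal E_\epsilon).$$
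This function involves only the first window, so $O^\epsilon:=O^P[G_\epsilon]$ does not depend on $P$. Hence $\operatorname{Err}(O^\epsilon)=0$.

**Step 4: fast jumps.** The measure $m$ has constant phase on $\mathcal E_\epsilon$. Thus $O^\epsilon_{x,s}$ is a probability average of $U(s+\tau,0)^*K(x+\alpha)U(s,0)$ over $\alpha\in\mathcal E_\epsilon$. For these paths,
$$K(x+\alpha)=U_\circ(s+\tau,s)\,|x+a\rangle\langle x|\;e^{i\vartheta}W_1^*W_2.$$
Here $|\vartheta|\le c\epsilon$, and $W_1,W_2$ are the operators $W_\gamma$ of two paths in $\{x,x+y\}$ on $[s,s+\epsilon]$.

Apply (10) and (8) to $U(s,0)\Psi$ and $U(s,0)A\Psi$. Both come from words of type $(3,\mathbb R)$. It follows that (11), for $O=O^\epsilon-\Pi$, is at most $c\epsilon$. Therefore $\operatorname{Err}(\Pi)\le c\epsilon$ for every $\epsilon$. ∎

## 4. The spectral gap

Fix $\tau\ge t_0$. Let $V_z$ be the memory potential $V_{\gamma\gamma}$ of the constant path $\gamma\equiv z$ on $[0,\tau]$. For $a\in\{0\}\cup\mathcal S$ and large $N$, define bounded operators on $\mathcal B$ by
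$$(\mathcal R^a\Phi)(V)(x',x)=\delta_{x'x}\,\Phi(S_\tau V+V_{x+a})(x+a,x+a),$$
$$\mathcal K_N^a=\frac1N\sum_{s=N+1}^{2N}\mathcal L_s\,\mathcal R^a\,\mathcal L_{4N-s-\tau}.$$

**Lemma 4.** *For fixed $\tau$ and $a$, $\|\mathcal L_{4N}-\mathcal K_N^a\|\to0$ as $N\to\infty$.*

*Proof.* Put $\mathcal D_N=\mathcal L_{4N}-\mathcal K^a_N$, and let $\|\Phi\|\le1$.

The operator $\mathcal R^a$ is (4) with both paths held at $x+a$, since then $I=1$ and the phases cancel. So $\mathcal L_s\mathcal R^a\mathcal L_{4N-s-\tau}\Phi$ has the expansion (6) with one change. On both sides, the propagator on $[s,s+\tau]$ is replaced by $U_\circ(s+\tau,s)|x+a\rangle\langle x|$, and the result is summed over $x$. For real $V$ the same termwise bounds hold.

First let $V$ be real and in a bounded set. By (5), the terms with some $r_i<3N$ contribute $O(e^{-2gN})$ to either expansion. Every other term of (6) is a multiple of $\langle A\rangle_\Omega$, with $A$ as in Proposition 3. Its modified version is the same multiple of $\sum_x\langle\Pi_{x,s}^*A\Pi_{x,s}\rangle_\Omega$. The coefficients have total mass at most $Me^{R\|V\|}$. Proposition 3 applies uniformly in the cutoff $\Delta$, and gives $\|(\mathcal D_N\Phi)(V)\|\to0$ uniformly.

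Next, Lemma 1 gives, for all complex $V$,
$$\|(\mathcal D_N\Phi)(V)\|\le ce^{R\|V\|/2}.\tag{18}$$
Take any bounded sequences $\Phi_N,V_N,F_N$ and unit vectors $\varphi_N,\varphi_N'$. The entire functions
$$z\mapsto\langle\varphi_N',(\mathcal D_N\Phi_N)(\operatorname{Re}V_N+z\operatorname{Im}V_N)\varphi_N\rangle$$
are locally uniformly bounded and tend to zero for real $z$. By Vitali's theorem they tend to zero at $z=i$. The convergence is therefore uniform on bounded sets of complex potentials. Finally, (18) makes $e^{-R\|V\|}\|(\mathcal D_N\Phi)(V)\|$ uniformly small for large $\|V\|$. ∎

For $\kappa\in\mathbb T^d$, let $\mathcal B_\kappa$ be the closed subspace of those $\Phi\in\mathcal B$ for which
$$\Phi(V(\cdot,\cdot-z))(x'+z,x+z)=e^{i\kappa\cdot z}\,\Phi(V)(x',x)\qquad\text{for all }V,x',x,z.$$
It contains $e^{i\kappa\cdot X}$ and is invariant under $\mathcal L_t$ and $\mathcal L_t^\theta$ for $t\geq t_0$.

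**Proposition 5.** *There are a bounded functional $\pi$ on $\mathcal B_0$ and constants $c,\nu>0$ such that*
$$\|\mathcal L_t\Phi-\pi(\Phi)\mathbf 1\|\le ce^{-\nu t}\|\Phi\|\qquad(\Phi\in\mathcal B_0,\ t\ge t_0).\tag{19}$$
*If $e^{i\kappa\cdot y}\ne1$ for some $y\in\mathcal S$, then $\|\mathcal L_t|_{\mathcal B_\kappa}\|$ decays exponentially, locally uniformly in such $\kappa$.*

*Proof.* By (5),
$$\|\Phi(S_\tau V+V_z)-\Phi(V_z)\|\le ce^{-g\tau}e^{R\|V\|}\|\Phi\|,$$
with $c$ independent of $\tau\geq t_0$ and $z$. For $\Phi\in\mathcal B_\kappa$ we have $\Phi(V_z)(z,z)=e^{i\kappa\cdot z}\,l(\Phi)$, where $l(\Phi)=\Phi(V_0)(0,0)$. Define
$$\mathcal Q_N\Phi=\frac1N\sum_{s=N+1}^{2N}l(\mathcal L_{4N-s-\tau}\Phi)\;\mathcal L_se^{i\kappa\cdot X},$$
which does not depend on $a$. Lemmas 1 and 4 give, uniformly in $\kappa$,
$$\|(\mathcal L_{4N}-e^{i\kappa\cdot a}\mathcal Q_N)|_{\mathcal B_\kappa}\|\le ce^{-g\tau}+o(1)\qquad(N\to\infty).\tag{20}$$
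Choosing first $\tau$ and then $N$ makes the right side as small as we wish.

Suppose $e^{i\kappa\cdot y}\neq1$. Comparing $a=0$ with $a=y$ in (20) shows that $(1-e^{i\kappa\cdot y})\mathcal L_{4N}$ is arbitrarily small on $\mathcal B_\kappa$. Thus $\|\mathcal L_{4N}|_{\mathcal B_\kappa}\|\le\frac12$ for some $N$, also for nearby $\kappa$. The semigroup law and Lemma 1 give exponential decay.

For $\kappa=0$, the range of $\mathcal Q_N$ lies in $\mathbb C\mathbf 1$. So $\mathcal L_t$ decays exponentially on $\mathcal B_0/\mathbb C\mathbf 1$. Write $\mathcal L_t\Phi=c_t\mathbf 1+\Phi_t$ with $\|\Phi_t\|\le ce^{-\nu t}\|\Phi\|$. For $t'\ge t+t_0$ we have $\|\mathcal L_{t'}\Phi-c_t\mathbf 1\|\le M\|\Phi_t\|$. Hence $c_t$ converges exponentially to a limit $\pi(\Phi)$, which proves (19). ∎

## 5. Proof of (I) and (II)

**Relaxation.** Given $B_i$ and $t_i$ as in (I), put
$$\Phi(V)=\big\langle U^{\bar V}(t_n,0)^*B_nU^V(t_n,t_{n-1})B_{n-1}\cdots B_1U^V(t_1,0)\big\rangle_\Omega.\tag{21}$$
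Then $\Phi\in\mathcal B_0$, $\|\Phi\|\le1$, and
$$\langle B_n(t+t_n)\cdots B_1(t+t_1)\rangle_\rho=\operatorname{Tr}\big(\rho\,(\mathcal L_t\Phi)(0)\big).$$
For banded $B_i$ this identity follows from (3) by cutting the paths at time $t$. The general case follows by bounded strong approximation.

Now (19) proves convergence to $\langle B_n(t_n)\cdots B_1(t_1)\rangle_\infty:=\pi(\Phi)$. It also proves clustering, because $\langle B_2(t)B_1\rangle_\infty=\pi((\mathcal L_tB_2)B_1)$. Translation-invariant contractions are the multipliers in the unit ball of $L^\infty(\mathbb T^d)$. The case $n=1$ therefore gives exponential convergence of $\zeta_t$ in $L^1$ to a probability density $\zeta$ independent of $\rho$.

**Decoherence.** Take $\tau=t_0$. By Lemma 4, fix $N$ so that $\mathcal L:=\mathcal L_{4N}=\mathcal K+\mathcal D$, with $\mathcal K=\mathcal K_N^0$ and $\|\mathcal D\|\le\frac12$. Then
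$$\mathcal L^n=\mathcal D^n+\sum_{j<n}\mathcal L^{n-1-j}\mathcal K\mathcal D^j .$$
Let $B$ be a contraction whose kernel $B(x',x)$ vanishes unless $x-x'=z$.

The operator $\mathcal R^0$ uses only diagonal entries. A diagonal entry of $(\mathcal L_{4N-s-\tau}\mathcal D^jB)(V)$ is a signed sum of $2^j$ averages of path integrals over a time at most $4N(j+1)$. The integrands are bounded by $e^{2\|V\|/g}$, and they vanish unless $|\gamma|+|\gamma'|\ge|z|$. By (1), for some $\nu>0$,
$$\|\mathcal K\mathcal D^jB\|\le c\min(2^{-j},e^{cj-\delta|z|})\le c\,2^{-j/2}e^{-\nu|z|}.$$
With Lemma 1, this gives $\|\mathcal L_tB\|\le c(e^{-\nu|z|}+e^{-\nu t})$, after decreasing $\nu$.

Optimizing the phases of the entries of $B$ gives the decoherence bound. Letting $t\to\infty$ shows that the Fourier coefficients of $\zeta$ decay exponentially, so $\zeta$ is real-analytic. This completes (I).

**The generating function.** Work on $\mathcal B_0$. By (19), we can fix $t_*\geq t_0$ so that $\mathcal L_{t_*}$ is the projection $\Phi\mapsto\pi(\Phi)\mathbf 1$ plus a complementary part of norm at most $1/8$. By Lemma 1 and analytic perturbation theory, for small $\theta$ the operator $\mathcal L_{t_*}^\theta$ has a simple eigenvalue near $1$, with analytic rank-one projection $\mathcal P_\theta$. The $n$th power of its complementary part is $O(4^{-n})$.

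Every $\mathcal L_t^\theta$ with $t\ge t_0$ commutes with $\mathcal P_\theta$, and so acts on its range by a scalar. These scalars are multiplicative in $t$ and are $1+O(|\theta|)$ on $[t_0,2t_*]$. They therefore equal $e^{t\Lambda_F(\theta)}$, with $\Lambda_F$ analytic and $\Lambda_F(0)=0$. On a small complex ball, after decreasing $\nu$,
$$\mathcal L_t^\theta=e^{t\Lambda_F(\theta)}\big(\mathcal P_\theta+O(e^{-\nu t})\big).\tag{22}$$
The radius and all bounds are uniform for bounded $F$.

For $\rho$ as in (II) and small $\theta$, the operator $e^{\theta\cdot X}\rho$ is trace class, and $\operatorname{Tr}(\rho_te^{\theta\cdot X})=\operatorname{Tr}((\mathcal L^\theta_t\mathbf 1)(0)\,e^{\theta\cdot X}\rho)$. Thus, for large $t$,
$$\log\operatorname{Tr}(\rho_te^{\theta\cdot X})=t\Lambda_F(\theta)+b_\rho(\theta)+O(e^{-\nu t}),\tag{23}$$
with $b_\rho$ analytic and $b_\rho(0)=0$. Cauchy's estimates give the mean and covariance. Taking $\theta=i\kappa/\sqrt t$ gives the central limit theorem.

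**Positivity of $D$.** Suppose $e\cdot De=0$ for some $e\ne0$. Then $e\cdot X$ has bounded variance. Hence $|\operatorname{Tr}(\rho_te^{ike\cdot X})|\ge\frac12$ for all $t$ and all sufficiently small real $k$. By (A), some $y\in\mathcal S$ has $e\cdot y\ne0$. Proposition 5 then shows that this characteristic function tends to zero for small $k\ne0$, a contradiction.

**Local limit theorem.** If $\mathcal S$ generates $\mathbb Z^d$, Proposition 5 makes $\operatorname{Tr}(\rho_te^{i\kappa\cdot X})$ exponentially small outside any neighborhood of $0\in\mathbb T^d$. Near zero use (23), with
$$\Lambda_F(i\kappa)=iv\cdot\kappa-\kappa\cdot D\kappa+O(|\kappa|^3),\qquad b_\rho(i\kappa)=O(|\kappa|).$$
Fourier inversion gives the stated Gaussian. Up to exponentially small terms, the error is bounded by $c\int(|\kappa|+t|\kappa|^3)e^{-t|\kappa|^2/c}d\kappa=O(t^{-(d+1)/2})$.

**Smoothness in $F$.** Take $\rho=n_0$. Let $d_n(F)$ be the increment, between times $n$ and $n+1$, of the mean or covariance of $X$. By (23), $d_n$ converges exponentially to $v$ or $2D$, uniformly on any ball.

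Each $F$-derivative in (4) contributes a factor at most $t(|\gamma|+|\gamma'|)$. By (1), $\|d_n\|_{C^k}\le c_ke^{c_*n}$, with $c_*$ independent of $k$. Apply the interpolation inequality
$$\|f\|_{C^j}\le c_{j,k}\|f\|_{C^0}^{1-j/k}\|f\|_{C^k}^{j/k}$$
to $d_{n+1}-d_n$, with $k$ large. It shows that $d_n$ converges in every $C^j$.

**Green–Kubo formula.** Let $\Psi_0=\delta_0\otimes\Omega$. Formula (2) gives $X(t)\Psi_0=\int_0^tJ(s)\Psi_0\,ds$, so $v=\pi(J)$. Hence $\Phi_u=(\mathcal L_uJ_e)J_e$ has norm $O(e^{-\nu u})$. By (19) and Lemma 1,
$$\langle J_e(s+u)J_e(s)\rangle_{n_0}=\pi(\Phi_u)+O(e^{-\nu(s+u)}).$$
Integrating gives
$$\|e\cdot(X(t)-vt)\Psi_0\|^2=2t\operatorname{Re}\int_0^\infty\pi(\Phi_u)\,du+O(1).$$
This completes (II). ∎

## 6. Proof of (III)

Now $U$ denotes the propagator with $V=0$, and $\Psi_t=U(t,0)\Psi_0$. Let $Q$ be the second quantization of multiplication by $\omega$. It represents the heat given to the reservoirs. Put $Y=Q-F\cdot X$. Write $\mathbb P_t$ and $\mathbb E_t$ for the joint law of the commuting operators $X,Q$ in $\Psi_t$, and its expectation.

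**An exact fluctuation relation.** The $n$-boson component of $\Psi_t$ at particle position $x$ is
$$\frac{(-i)^n}{\sqrt{n!}}\int_{\gamma:0\to x}m(d\gamma)\,e^{i\int F\cdot\gamma_u\,du-\Sigma(\gamma)}\prod_{j=1}^nh_\gamma(z_j,\omega_j).$$
The reversal $\tilde\gamma_u=\gamma_{t-u}-x$ maps paths $0\to x$ to paths $0\to-x$. It preserves $\Sigma$, and it changes the force phase by a constant. By (C), it preserves $m$ and satisfies
$$h_{\tilde\gamma}(z-x,-\omega)=e^{-i\omega t}e^{-\beta\omega/2}h_\gamma(z,\omega).$$
Taking squared moduli gives, for every measurable $G\ge0$, the Crooks-type identity
$$\mathbb E_t\,G(-X,-Q)=\mathbb E_t\big[e^{-\beta Q}G(X,Q)\big].\tag{24}$$

**Heat and work differ by a tight variable.** For small real $\theta$, let $\mathbb P_{t,\theta}$ be the probability law proportional to $e^{\theta\cdot X}\mathbb P_t$. We claim that, for large $t$ and $K\ge2$,
$$\mathbb P_{t,\theta}(|Y|>K)\le c\,(K^{-1}+|\theta|),\tag{25}$$
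uniformly for bounded $F$.

Let $0\le r\le1$, and put $Z_t=e^{-irF\cdot X}U(t+r,t)$. Since $e^{irQ}$ translates the fields in time,
$$e^{irY}\Psi_t=e^{-irF\cdot X}U(t+r,r)\Psi_0=Z_t\,U(t,0)\,Z_0^*\Psi_0.\tag{26}$$
The operator $Z_t$ is within $r\|T\|$ of $\sum_xn_x\otimes W_{\gamma\equiv x}$, with constant paths on $[t,t+r]$. By (8) and (10), $\|(Z_t-1)\Psi_t\|\le cr$ for all $t\geq0$. Hence
$$|\mathbb E_te^{irY}-1|\le cr.$$

By (26), $\mathbb E_te^{\theta\cdot X+irY}$ is an integral over a left path on $[0,t]$ and a right path on $[r,t+r]$. Formula (3) remains valid if the indicators are taken to vanish outside these intervals. Cutting at times $r$ and $t$ gives
$$\mathbb E_te^{\theta\cdot X+irY}=\int_{\gamma'_0=0}\overline{m(d\gamma')\,e^{i\int_0^rF\cdot\gamma'_udu-\Sigma(\gamma')}}\;(\mathcal L^\theta_{t-r}\Xi)(V_{\gamma'\emptyset})(\gamma'_r,0).$$
Here $\gamma'$ runs over paths on $[0,r]$, $V_{\gamma'\emptyset}$ is the memory potential with the right path omitted, and
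$$\Xi(V)=e^{(\theta-irF)\cdot X}\langle U^V(r,0)\rangle_\Omega\,e^{-\theta\cdot X}.$$
By (1) and (2), $\Xi$ lies in $\mathcal B_0$ with uniformly bounded norm.

By (22) and (23), the ratio
$$\chi_t(r,\theta)=\mathbb E_te^{\theta\cdot X+irY}\big/\,\mathbb E_te^{\theta\cdot X}$$
is therefore analytic and uniformly bounded on a small complex ball in $\theta$, for large $t$. Cauchy's estimate gives $|\chi_t(r,\theta)-1|\le c(r+|\theta|)$. Now (25) follows from the standard truncation inequality
$$\mathbb P_{t,\theta}(|Y|>K)\le K\int_0^{2/K}\big(1-\operatorname{Re}\chi_t(r,\theta)\big)\,dr.$$

**Nonzero drift.** By (24), $\mathbb E_te^{-\beta Q}=1$. Together with (25) at $\theta=0$, this gives
$$\mathbb P_t(F\cdot X<-2K)\le e^{-\beta K}+c/K.$$
Suppose $F\ne0$ and $F\cdot v\le0$. By the central limit theorem and $D>0$, the left side has lower limit at least $\frac12$ for every $K$. This is impossible for large $K$. Hence $F\cdot v>0$.

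**Fluctuation symmetry and Einstein relation.** Restrict to $|F|\le1$. Choose $K$ large and $|\theta|$ small, so that the right side of (25) is at most $\frac12$. By (24),
$$\tfrac12\,\mathbb E_te^{\theta\cdot X}\le\mathbb E_t\big[e^{\theta\cdot X}1_{|Y|\le K}\big]=\mathbb E_t\big[e^{-\beta Y}e^{-(\theta+\beta F)\cdot X}1_{|Y|\le K}\big]\le e^{\beta K}\,\mathbb E_te^{-(\theta+\beta F)\cdot X}.$$
Thus $\Lambda_F(\theta)\le\Lambda_F(-\theta-\beta F)$ for small real $\theta$ and $F$. Replacing $\theta$ by $-\theta-\beta F$ gives equality, which extends to complex $\theta$ by analyticity.

In particular $\nabla\Lambda_F(-\beta F/2)=0$. The third $\theta$-derivatives of $\Lambda_F$ are bounded uniformly in $F$, so Taylor's formula gives
$$v(F)=\beta D(F)F+O(|F|^2).$$
Since $D$ is continuous, the Einstein relation follows.

**Return to equilibrium.** Let $F=0$, in the setting of [2]. Their Assumption B gives exponential decay of $C$ on the strip $-\beta\le\operatorname{Im}z\le0$, and locally uniform convergence of its finite-volume versions there. Decrease $g$ if necessary, so that the bound in (B) holds on this strip.

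Take $B_i$ with exponentially decaying kernels, and $\Phi$ as in (21). In the finite-volume Gibbs correlation function, expand $e^{-\beta H}$ in $T$. By Wick's rule, an imaginary-time path $\sigma$ on $[0,\beta]$ contributes its hopping weight and a uniformly bounded Gaussian factor. It acts on the real-time paths as the potential
$$V_\sigma(u,z)=-\int_0^\beta C(u-ir)1_{\sigma_r=z}\,dr,\qquad\|V_\sigma\|\le c.$$

Divide the numerator and the denominator by the number of sites times the reservoir partition function. The denominator has a nonzero limit: [2, Lemma 4.1] states, for every coupling, that its reciprocal has a finite limit. For each fixed collection of jumps, the fraction of starting points for which all paths stay in the box tends to one. Dominated convergence therefore expresses the Gibbs correlation function as
$$\pi_\beta(\Phi)=\int_{\sigma_0=0}\mu_\beta(d\sigma)\,\Phi(V_\sigma)(\sigma_\beta,0),$$
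where $\mu_\beta$ is a finite complex measure and $\pi_\beta(\mathbf 1)=1$.

This formula defines a bounded functional on $\mathcal B_0$. Stationarity of the finite-volume Gibbs state gives $\pi_\beta(\Phi)=\pi_\beta(\mathcal L_t\Phi)$. By (19), the right side tends to $\pi(\Phi)$. Hence $\pi_\beta(\Phi)=\pi(\Phi)$. The identity extends to norm limits of the $B_i$, which covers the translation-invariant observables of [2]. ∎
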